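\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bC{{\mathbb C}}
\newcommand\cO{{\mathcal O}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cN{{\mathcal N}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cS{{\mathcal S}}
\newcommand\cU{{\mathcal U}}
\newcommand\hT{\widehat T}
\newcommand\II{\mathrm{II}}
\newcommand\IH{\mathit{IH}}
\newcommand\codim{\operatorname{codim}}
\newcommand\df{\operatorname{def}}

\title{Dual defective manifolds of large dimension}
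\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety whose dual variety is not a hypersurface. We prove that if $\dim X$ is large enough, then $X$ is a scroll, a Grassmannian $G(2,2m+1)$, a hyperplane section of this Grassmannian, or a fibration in such Grassmannians over a curve.
\end{abstract}
\maketitle

\section{Introduction}

Projective duality associates with a variety $X\subset\bP(V)$ the variety $X^*\subset\bP(V^*)$ of its tangent hyperplanes. The \emph{defect} of $X$ is $\df X=\codim X^*-1$, and $X$ is \emph{defective} if this number is positive. Every self-dual variety of codimension at least two is defective.

Bourel, Dickenstein and Rittatore \cite{BDR} characterized the equivariantly embedded self-dual toric varieties, and obtained the smooth ones without the appeal to Hartshorne's conjecture that is needed in \cite{Ein}. Fedorov \cite{Fe} has recently classified all smooth varieties with smooth dual. Behind these results lies an older problem: to classify all smooth defective varieties. It has been solved for toric varieties \cite{DR}, for homogeneous varieties \cite{KM}, and when $\df X\geq(\dim X+2)/3$ \cite{Ein,IR}. None of these results covers arbitrary manifolds of small defect.

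By \cite{BFS}, the problem reduces to \emph{prime Fano} manifolds, that is, Fano manifolds whose Picard group is generated by the hyperplane class. The known non linear examples are the Grassmannians $G(2,2m+1)$, their hyperplane sections, and the linear sections of dimension at least $7$ of the spinor tenfold. The conjectures of Ionescu and Russo \cite[\S4]{IR} predict that every example is obtained from a homogeneous variety by linear sections and projections.

In this paper we show that the known list is complete in large dimension, for every value of the defect (Theorem~\ref{thm:main}). Namely, there exists $n_0$ such that a smooth defective variety of dimension at least $n_0$ is a scroll, a Grassmannian $G(2,2m+1)$, a hyperplane section of it, or a fibration in such Grassmannians over a curve. In particular, at most finitely many deformation families of defective prime Fano manifolds remain to be found. We do not compute $n_0$, and we do not settle the problem below that bound.

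It suffices to treat defect one. Then $\dim X=2b+1$, and the lines through a general point form a manifold $L$ of dimension $b$ in $\bP^{2b}$, about which Barth's theorem says nothing. We prove a substitute: if $\deg L$ exceeds a fixed power of $b$, then the first two Chern classes of $L$ are multiples of powers of the hyperplane class. This turns out to be incompatible with the defect. Hence $\deg L$ is small, and we deduce that $L$ is a rational normal scroll.

Several ingredients have precedents. Fedorov \cite{Fe} compared the two expressions for the Chern character of the conormal variety when $X^*$ is smooth, and we use his consequence of a theorem of Biran and Jerby \cite{BJ}. The use of ruled joins is Deligne's (see \cite{FL}). Arrondo and Caravantes \cite{ArC} studied Picard groups by combining the double point formula with the Hodge index theorem.

Section~\ref{sec:prelim} fixes the notation. In Section~\ref{sec:conormal} we study the conormal variety, and in Section~\ref{sec:chains} we use it to bound the entry loci of $L$. Section~\ref{sec:barth} contains the substitute for Barth's theorem, from which the bound on $\deg L$ is derived in Section~\ref{sec:degree}. The classification is completed in Section~\ref{sec:class}.

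\section{Preliminaries}\label{sec:prelim}

In this section we recall the facts about secant varieties and lines that we need. We work over $\bC$, and cohomology has rational coefficients unless otherwise stated. A class is \emph{standard} if it is a multiple of a power of the hyperplane class. We put $p_j=j!\operatorname{ch}_j$, and write $\equiv$ for equality in $K$-theory up to trivial bundles.

We use the Lefschetz theorems and the Hodge--Riemann relations for intersection cohomology \cite{dCM}, together with the following facts about an irreducible variety $J$.
\begin{itemize}
\item[(I1)] If $J$ is covered by $q+1$ affine open sets, then $\IH_c^j(J)=0$ for $j<\dim J-q$.
\item[(I2)] Removing a closed subset of codimension $>j$ does not change $\IH^j(J)$.
\item[(I3)] A cohomology class that vanishes in $\IH^*(J)$ vanishes on every smooth variety mapping to $J$.
\end{itemize}

\subsection{Secant varieties and entry loci}

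Let $Z\subset\bP(T)$ be smooth, non linear and non degenerate. We denote by $\hT_Z\subset T\otimes\cO_Z$ the bundle of affine tangent spaces and by $\cG_Z=N_Z(-1)$ the quotient. Let $SZ$ be the secant variety and $\delta(Z)=2\dim Z+1-\dim SZ$. The following results are in \cite{Zak,La}.
\begin{itemize}
\item[(Z1)] If $SZ\neq\bP(T)$, then $\dim SZ\geq\frac32\dim Z+1$.
\item[(Z2)] If a hyperplane is tangent to $Z$ along a subvariety $\Gamma$, then the join of $\Gamma$ and $Z$ has dimension $\dim\Gamma+\dim Z+1$.
\item[(BL)] The map $H_j(Z,\bZ)\to H_j(\bP(T),\bZ)$ is bijective for $j<\delta(Z)$ and surjective for $j=\delta(Z)$.
\end{itemize}

Blow up the diagonal of $Z\times Z$, with exceptional divisor $E$, and let $\cS$ be the $\bP^1$-bundle of secant lines over this blow-up. Subscripts $1,2$ denote pullbacks from the factors, $\iota$ is the involution exchanging them, and $\eta$ is the pullback of the hyperplane class by $\cS\to SZ$. The general fibres of $\cS\to SZ$ are the \emph{entry loci}. They are smooth of dimension $\delta(Z)$.

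\begin{lemma}\label{lem:entry}
Assume $\delta(Z)>0$. Let $\Sigma\subset\cS$ be an entry locus, or the preimage of a general linear subspace of codimension $r$ disjoint from $Z$. On $\Sigma$ the two hyperplane classes agree, say $H_1=H_2=H$. The quotient $\bar\Sigma=\Sigma/\iota$ is smooth, and after pullback to $\Sigma$,
\begin{equation}\label{eq:entry}
T_{\bar\Sigma}\equiv\hT_{Z,1}(H)+\hT_{Z,2}(\eta)+\cO(2H-2\eta)-r\,\cO(\eta).
\end{equation}
On an entry locus $\eta=0$, and $H$ descends to an ample base point free class. If $c_1(\cG_Z)=tH$, then $-K_{\bar\Sigma}=(\dim Z+3-2t)H$, and so $\delta(Z)\geq\dim Z+2-2t$.
\end{lemma}

\begin{proof}
Write $\cS=\bP(\cU)$, so that $c_1(\cU^*)=H_1+H_2-E$. On $\Sigma$ we have $\cU=\cO(-H_i)\oplus\cO(-\eta)$ for $i=1,2$. Hence $H_1=H_2$ and $E=H-\eta$. On a fibre, $H$ is the Pl\"ucker class of the secant line, which is ample. The tangent bundle of the blow-up is $\equiv T_{Z,1}+T_{Z,2}(-E)+\cO(E)$, and the relative tangent bundle of $\cS$ restricts to $\cO(-E)$. The fixed locus of $\iota$ is $E$, so passing to the quotient replaces $\cO(E)$ by $\cO(2E)$. This gives \eqref{eq:entry}. The last inequality is the Kobayashi--Ochiai bound.
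\end{proof}

\subsection{Lines on defective manifolds}

We use the following results, due to \cite{BSW,BFS,Ein,Hw} and \cite{IR}. They are all stated in \cite[\S\S2--3]{IR}.

\begin{theorem}\label{thm:known}
Let $X$ be a projective manifold of dimension $n$.

$(1)$ Suppose that $X$ is covered by a family of lines $l$ with $-K_X\cdot l\geq(n+3)/2$. Then these lines span an extremal ray. The general fibre $F$ of its contraction is prime Fano of index $-K_X\cdot l$, and the lines of the family through a general point $x\in F$ form a smooth irreducible non degenerate subvariety of $\bP(T_xF)$.

$(2)$ If $\df X=k>0$, then $(1)$ applies with $-K_X\cdot l=(n+k+2)/2$. If $F$ is linear, then $X$ is a scroll. Otherwise $\df F=k+n-\dim F\leq(\dim F+2)/3$. \qed
\end{theorem}

\emph{From now on, and until the end of Subsection~\ref{ssec:scroll}, $X\subset\bP(V)$ is a prime Fano manifold of defect one and dimension $n=2b+1$, and $b$ is larger than a suitable absolute constant.}

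Let $h$ be the hyperplane class. Then $-K_X=(b+2)h$ and $c_1(\hT_X)=-bh$. Fix a general point $x\in X$ and put $T=T_xX$. The lines through $x$ form a manifold $L\subset\bP(T)=\bP^{2b}$ of dimension $b$, and sweep out a cone $C_x$. We denote by $H$ the hyperplane class of $L$, and set
\[
d=\deg L,\qquad\cG=\cG_L,\qquad s=\codim SL=\delta(L)-1.
\]
Let $\II$ be the second fundamental form of $X$ at $x$. Each hyperplane $\xi$ tangent at $x$ gives a quadric $q_\xi=\xi\circ\II$ containing $L$. For general $\xi$ this quadric has corank one, and its vertex is the point of $L$ given by the contact line of $\xi$.

\begin{lemma}\label{lem:L}
$(1)$ The degree $d$ is odd.

$(2)$ On the $\bP^1$-bundle over $L$ that resolves $C_x$ we have $\hT_X\equiv\cG(-h)-\cG$. In particular, $c_1(\cG)=tH$ and $p_2(\cG)=gH^2$ if and only if on this bundle
\begin{equation}\label{eq:tg}
p_2(\hT_X)=(b-2t)h^2,\qquad p_3(\hT_X)=(3t-3g-b)h^3.
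\end{equation}

$(3)$ The bundle $\cG^*(bH)$ is globally generated. If $\II(w,\cdot)$ has rank $b'$ at a point $w\in L$, then $L$ is cut out near $w$ by forms of degree at most $b-b'+2$.

$(4)$ Every point of $X$ is joined to $x$ by a limit of general chains of three lines.
\end{lemma}

\begin{proof}
(1) The section $dq_\xi$ of $N_L^*(2)$ vanishes at a single reduced point. So $c_b(N_L^*(2))=1$, while $c_b(N_L)=d^2$.

(2) On each line through $x$, $\hT_X$ splits as $\cO^{b+2}\oplus\cO(-1)^b$. The trivial part is the pullback of an extension of $\hT_L$ by $\cO$, and the quotient is $\cG(-h)$. Now use $h^2=hH$.

(3) Write $X$ near $x$ as the graph of $\sum_{j\geq2}f_j$, with $f_j$ homogeneous of degree $j$. Then $L$ is the zero scheme of the $f_j$. On the line $l$ with direction $w$ and affine coordinate $\tau$, write $N_X(-1)|_l=\bigoplus\cO(a_i)$, where $a_i\geq0$ and $\sum a_i=b$. For $u\in T$, the vector field $\tau u$ defines a section of $N_X|_l$ with expansion $-\sum_j df_j(w)(u)\tau^j$. If the terms with $j\leq\max a_i+1$ vanish, so does the section. Hence these $f_j$ span the conormal space of $L$ at $w$. The term $j=2$ shows that at least $b'$ of the $a_i$ are positive, so $\max a_i\leq\min(b,b-b'+1)$.

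(4) By \cite{HK} and Terracini's lemma, it suffices to show that three general tangent spaces of $L$ span $T$. Otherwise, the projection $L\dashrightarrow\bP^{s-1}$ from the span of two of them is not dominant. Some hyperplane is then tangent to $L$ along a fibre, which has dimension at least $b-s+1$. By (Z2), $\dim SL\geq2b-s+2$, which is absurd.
\end{proof}

\section{The conormal variety}\label{sec:conormal}

In this section we show that the Chern classes of $X$ cannot all be standard in degrees at most three.

Let $W\subset X\times X^*$ be the conormal variety, and let $W\xrightarrow{\pi}Y\xrightarrow{\varphi}\bP(V^*)$ be the Stein factorization of its second projection. Let $h'$ be the hyperplane class of $\bP(V^*)$. As $W$ is a projective bundle over $X$, it is smooth of Picard number two, and $-K_W=2h+(\codim X)h'$.

A divisor of $W$ that does not dominate $Y$ has class proportional to $h'$. Hence the fibres of $\pi$ of dimension at least two fill a locus of codimension at least two in $W$. Let $Y^\circ$ be the open set over which the fibres have dimension at most two, and put $W^\circ=\pi^{-1}(Y^\circ)$. The complement of $Y^\circ$ has codimension at least $4$.

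By \cite[Theorem 4.1]{AW}, a contraction of a manifold supported by $K+rA$, with $A$ ample, has smooth target under each fibre of dimension at most $r$, and is a projective bundle near each fibre of dimension $r-1$. With $r=2$, we see that $Y^\circ$ is smooth. Let $\hT_Y\to V^*\otimes\cO$ be the differential of the cone over $\varphi$, and put $\cN=V^*-\hT_Y$, a class of rank two on $Y^\circ$. Finally, let $X^\circ\subset X$ be the open set covered by free lines.

\begin{lemma}\label{lem:W}
$(1)$ $W^\circ$ is the zero scheme of the natural section of $\hT_Y^*(h)$ on $Y^\circ\times\bP(V)$. Its fibres are lines, except over a smooth subvariety $R$ of codimension $3$, where they are planes.

$(2)$ At a general point $(z,\xi)$ of $\pi^{-1}(R)$ the quadric $q_\xi$ has corank two.

$(3)$ The fibres over $Y^\circ\setminus R$ and over general points of $R$ map into $X^\circ$.
\end{lemma}

\begin{proof}
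The kernel of $d(\varphi\pi)$ at $(z,\xi)$ is identified with the kernel of $q_\xi$. Let $l$ be a fibre of dimension one, and let $j=\dim\ker d\varphi$ at its image. Then $q_\xi$ induces a non degenerate form on $N_{l/X}/\cO^j$ with values in $\cO(1)$. This bundle has rank $2b-j$ and degree $b$, so $j=0$.

The zero scheme in (1) contains $W^\circ$, and by the above its other components meet $W^\circ$ in codimension at least two. It has connected fibres, and it is locally connected in dimension $\dim W-1$ by Grothendieck's connectedness theorem. So there are no other components. Being a generically reduced local complete intersection, it equals $W^\circ$. Near a plane fibre, $W^\circ$ is a hypersurface $\sum u_iy_i=0$ in $Y^\circ\times\bP^2$. As $W$ is smooth, the three forms $du_i$ are independent. This proves (1).

Since $\varphi$ is finite, at a general point of $R$ the line $\ker d\varphi$ is not tangent to $R$. For general $y$ it is therefore not contained in the image $\{\sum y_i\,du_i=0\}$ of $d\pi$. This proves (2).

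Let $l$ be a line in a fibre, passing through a point where $q_\xi$ has corank at most two. The ample part of $T_X|_l$ is isotropic for $q_\xi$, so its rank is at most $b+1$. As $N_{l/X}$ has degree $b$ and summands of degree at most one, $l$ is free. This proves (3).
\end{proof}

The two descriptions of $W^\circ$ give
\[
T_W\equiv\hT_X(h)+(V^*-\hT_X^*)(h')\equiv(V^*-\cN)(h')+\cN^*(h).
\]
Thus the class $\cE=\hT_X-\cN^*$, of rank $2b$, satisfies $\cE(h)=\cE^*(h')$. In degree one this gives $c_1(\cN)=bh'$. In degree three, wherever \eqref{eq:tg} holds, it gives
\begin{equation}\label{eq:cubic}
-gh^3+th^2h'-\tfrac12\bigl(p_2(\cN)+bh'^2\bigr)h+\tfrac16\bigl(2p_3(\cN)+3p_2(\cN)h'+bh'^3\bigr)=0.
\end{equation}

Let $\Theta\subset Y^\circ$ be the threefold lying over a general $\bP^5$. Put $W_\Theta=\pi^{-1}(\Theta)$ and
\[
\delta_j=\frac{h^{1+j}h'^{3-j}\cdot W_\Theta}{hh'^3\cdot W_\Theta}.
\]
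The class $\pi_*h^{1+j}$ is the $j$-th complete symmetric function of the Chern roots of $\cN$. So $\delta_1=b$, and $b\delta_3\leq\delta_2^2$ by the Khovanskii--Teissier inequality. By Porteous' formula,
\[
\gamma:=\delta_3-2b\delta_2+b^3
\]
is a positive multiple of the number of points of $R\cap\Theta$.

\begin{lemma}\label{lem:ram}
The variety $R$ is not empty, that is, $\gamma>0$.
\end{lemma}

\begin{proof}
Otherwise $\Theta\to\bP^5$ is unramified, and hence an embedding \cite{FL}. The threefold $\Theta$ is subcanonical, so it is the zero locus of a section of a rank two bundle $\cF$. As $W$ is Fano, Kawamata--Viehweg vanishing gives $H^i(Y,\cO(m))=0$ for $0<i<\dim Y$ and all $m$. Hence $H^1_*(\cO_\Theta)=0$, and $H^2_*(\cF)=H^3_*(\cF)=0$. A rank two bundle on $\bP^5$ with this property splits \cite{KPR}.

So $\Theta$ is a complete intersection of degrees $d_1\leq d_2$, with $d_2\geq2$. Its first equation lifts to an equation of $X^*$, whose differential defines a rational section of $\pi$. The closure of this section is a divisor of class $h-(d_2-1)h'$. It is negative on the lines in the fibres of $W\to X$, which is absurd.
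\end{proof}

\begin{proposition}\label{prop:nonstandard}
There are no $g\in\bZ$ and $t\geq(b+2)/4$ such that \eqref{eq:tg} holds numerically on all complete surfaces and threefolds contained in $X^\circ$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:W}, $W_\Theta$ maps into $X^\circ$. Multiplying \eqref{eq:cubic} by $h'$ and by $h$, we obtain
\begin{align}
(1+g)\delta_2&=tb+\tbinom b2,\label{eq:zero}\\
(g-1)\delta_3&=t\delta_2-(2b-1)\bigl(\delta_2-\tbinom b2\bigr)-\tbinom b3.\notag
\end{align}
The first equation gives $g\geq0$. If $g=0$, then
\[
\gamma=b\Bigl(\frac{(b+1)(b+2)}6-t^2-\frac{t(b+1)}2\Bigr)<0,
\]
which is impossible. If $g\geq1$, we eliminate $t$ and find
\[
(g-1)\Bigl(\delta_3-\frac{\delta_2^2}b\Bigr)=\frac2b\,\delta_2^2-\frac{5b-3}2\,\delta_2+\frac{b(b-1)(5b-1)}6.
\]
The left side is at most $0$. The right side is positive, since its discriminant is $(-5b^2+6b+11)/12<0$.
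\end{proof}

\section{Chains of lines and entry loci}\label{sec:chains}

In this section we bound the entry loci of $L$.

Let $G\subset X\times X$ be the closure of the set of end points of general chains $l\cup l'$ of two lines. Let $w,w'$ be the directions of the two lines at the node. The sections of $T_X|_{l\cup l'}$ that vanish at one end span, at the other end, a space of dimension $\dim(\hT_wL+\hT_{w'}L)=n-s$. Hence $G$ has codimension $s$.

Let $J\subset\bP(V\oplus V)$ be the closure of the set of points $[\hat x:\hat y]$ with $(x,y)\in G$. Let $I$ be the closure of its image under $[\hat x:\hat y]\mapsto[\hat x-\hat y]$. Thus $I$ is swept out by the planes $\langle l,l'\rangle$. We put
\[
f=\dim J-\dim I.
\]
When $s=0$ we have $f=\delta(X)$.

\begin{lemma}\label{lem:span}
Let $v\in SL$ be general, and let $\kappa$ be the corank of $\II(v,\cdot)$. Then $\kappa\leq f+s-1$. Moreover, each component of the entry locus over $v$ spans at most a $\bP^{f-1}$ in $\bP(T)$. In particular, $f\geq s+3$.
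\end{lemma}

\begin{proof}
The cones over the varieties $SL$, for varying $x$, form a subvariety of codimension $s$ in $\bP(\hT_X)$. It maps onto $I$ with general fibres of dimension $f-1$. The differential of $\bP(\hT_X)\to\bP(V)$ at its general point has a kernel of dimension $\kappa$. So $\kappa-s\leq f-1$.

Let $(x,y)\in G$ be general and let $P$ be a general point of the line $xy$. The fibre of $J$ over $P$ is smooth of dimension $f$ at the corresponding point. For each chain $l\cup l'$ from $x$ to $y$, this fibre contains the curve of pairs in $l\times l'$ collinear with $P$. Hence the directions at $x$ of all these lines $l$ lie in a $\bP^{f-1}$.

In local coordinates, write $x=z+\epsilon w+O(\epsilon^2)$ and $y=z-\epsilon w'+O(\epsilon^2)$, where $z$ is the node. The map $(z,w,w',\epsilon)\mapsto(x,(x-y)/\epsilon,\epsilon)$ extends to $\epsilon=0$ as $(z,w+w',0)$. Where $w+w'=v$, its rank is $\dim G+1$, which is the maximal value. By the constant rank theorem, each component of the entry locus is a limit of sets of directions as above. This bounds its span. The component has dimension $s+1$, and it is not linear because its span contains $v\notin L$.
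\end{proof}

\subsection{A relative Barth theorem}

Let $M$ be the component of the variety of lines that contains the free lines, and let $U\to M$ be the universal line. Let $\lambda$ and $\mu$ be the two Chern classes of the dual tautological bundle. For $\alpha\in H^j(X)$, let $a\in H^{j-2}(M)$ be the integral of $\alpha$ along the lines. On any family of lines with two marked points $y,z$,
\begin{equation}\label{eq:jump}
\alpha(y)-\alpha(z)=(h_y-h_z)\,a.
\end{equation}

\begin{lemma}\label{lem:relbarth}
Let $j\in\{4,6\}$ and assume $j<f$. On a resolution $U_2$ of the main component of $U\times_XU$, the class $a_1-a_2$ is divisible by $\lambda_1-\lambda_2$.
\end{lemma}

\begin{proof}
Choose $\dim I+1$ linear forms without common zeros on $I$. On $J$ they vanish exactly along $\Delta=\{\hat x=\hat y\}$. By (I1), a class in $\IH^j(J)$ that vanishes near $\Delta$ is zero. Let $J^\circ=\{\hat x\neq0,\ \hat y\neq0\}$. By (I2), $\IH^j(J^\circ)=\IH^j(J)$. So $\alpha(x)-\alpha(y)$ vanishes in $\IH^j(J^\circ)$.

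Consider the $\bP^1\times\bP^1$-bundle over $U_2$ of chains with marked ends $x,y$ and node $z$. By (I3) and the Gysin sequence, $\alpha(x)-\alpha(y)$ is divisible there by $h_x-h_y$. The cohomology of this bundle is generated over $H^*(U_2)$ by $\xi_1=h_x-h_z$ and $\xi_2=h_y-h_z$, with relations $\xi_i^2=\psi_i\xi_i$, where $\psi_i=\lambda_i-2h_z$. By \eqref{eq:jump} we can write
\[
\xi_1a_1-\xi_2a_2=(\xi_1-\xi_2)(\beta_0+\beta_1\xi_1+\beta_2\xi_2+\beta_3\xi_1\xi_2).
\]
Comparing coefficients gives $a_1-a_2=(\beta_1+\beta_3\psi_2)(\lambda_1-\lambda_2)$.
\end{proof}

\begin{corollary}\label{cor:H4}
If $f\geq5$, then $H^4(X)=\bQ h^2$.
\end{corollary}

\begin{proof}
After subtracting a multiple of $h^2$ from $\alpha$, we have $a_1=a_2$ on $U_2$. Then $a$ vanishes on $L$, and hence on each of the three lines of the resolved family of chains in Lemma~\ref{lem:L}(4). By \eqref{eq:jump}, $\alpha$ vanishes on a projective manifold that maps onto $X$. So $\alpha=0$.
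\end{proof}

\begin{theorem}\label{thm:six}
We have $f\leq6$. Consequently $s\leq3$ and $\kappa\leq8$.
\end{theorem}

\begin{proof}
Assume $f\geq7$. We claim that $\alpha=p_3(\hT_X)$, after subtracting a multiple of $h^3$, vanishes on every complete threefold in $X^\circ$, and that it is zero if $s\leq2$. If $s=0$ this follows from (BL), so let $s\geq1$.

\emph{Step 1.} Let $\nu:\tilde X\to X$ be a sequence of blow-ups with smooth centres such that the strict transform $p:\tilde U\to\tilde X$ of $U$ is flat. We show that
\begin{equation}\label{eq:beta}
a=\beta_0+\beta_1\lambda+\beta_2\lambda^2\quad\text{in }\IH^4(\tilde U),\qquad\beta_i\in H^{4-2i}(\tilde X).
\end{equation}
By (I2), for this purpose we may remove from $\tilde X$ the image of the common zeros of $b+5$ general sections of $\lambda$. Then $\lambda^{b+5}=0$. The fibre square of $p$ is irreducible, and by Lemma~\ref{lem:relbarth} the class $(a_1-a_2)\sum_{i+j=b+4}\lambda_1^i\lambda_2^j$ vanishes on a resolution of it. Pushing forward to the first factor, we get
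\[
a\cdot\Bigl(d\lambda^4+\sum_{i=1}^4p_*(\lambda^{b+i})\lambda^{4-i}\Bigr)\in H^*(\tilde X)[\lambda].
\]
The classes $1,\lambda,\dots,\lambda^b$ define a direct summand of $Rp_*\mathit{IC}_{\tilde U}$, whose perverse cohomology is a Lefschetz submodule. By the relative hard Lefschetz theorem, $\lambda^4$ is injective on the graded pieces of the perverse filtration of $\IH^4(\tilde U)$ modulo $H^*(\tilde X)[\lambda]$. The other terms raise the perverse degree by less than $\lambda^4$ does. This proves \eqref{eq:beta}. Subtracting a multiple of $h^3$ from $\alpha$, we may assume $\beta_2=0$.

\emph{Step 2.} We show that there is a constant $c$ such that $a=c\mu$ numerically on complete surfaces in $U$ lying over $X^\circ$. The map $U\to X$ is smooth at free lines, so there $\tilde U$ is the whole fibre product.

Let $e\subset\tilde X$ be a curve contracted to $z\in X^\circ$, and let $C$ be a complete curve of lines through $z$ whose general member is free. The surface $e\times C\subset\tilde U$ is contracted in $U$. So \eqref{eq:beta} gives $\beta_1\cdot e=0$. Hence $\beta_1=ch$ over $X^\circ$.

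In the same way, every complete surface over $X^\circ$ that is contracted by $\nu$ is dominated by a surface in $\tilde U$ that is contracted in $U$. So $\beta_0$ vanishes on it. By the blow-up formula and Corollary~\ref{cor:H4}, $\beta_0=c'h^2$ on complete surfaces over $X^\circ$. Evaluating on the ruled surface over a curve in $L$ gives $c'=-c$. Thus $a=ch(\lambda-h)=c\mu$.

\emph{Step 3.} Note that $C_x\subset X^\circ$. Consider the chains of two lines from $x$, with node $z\in C_x$ and end $y$. By \eqref{eq:jump}, we have $\alpha(y)=c(h_y-h_z)h_yh_z$ on every complete threefold of such chains. The chains with a given end form a family of dimension at least $s+1\geq2$. So we can choose the threefold to be fibred in surfaces over a curve of points $y$, with $h_yh_z^2>0$. This gives $c=0$.

Hence $\alpha$ vanishes on all threefolds in the fibre $G_x$ of $G$. If $s\leq2$, the class of $G_x$ is a positive multiple of $h^s$, and the Hodge--Riemann relations give $\alpha=0$. In general, a complete threefold in $X^\circ$ is dominated by a complete threefold of chains of three lines from $x$. Each of the three lines has a marked point in $X^\circ$: respectively $x$, the first node, and the end. The claim now follows from \eqref{eq:jump} and Step 2.

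\emph{Step 4.} Thus \eqref{eq:tg} holds numerically on $X^\circ$ for some $t,g\in\bQ$. Lemma~\ref{lem:entry} gives $s\geq b+1-2t$, and then (Z1) gives $t\geq(b+2)/4$. By Proposition~\ref{prop:nonstandard}, it remains to show that $g\in\bZ$.

If $s\geq3$, this follows from (BL) applied to $L$. Let $s\leq2$. By \cite[Theorem A]{BJ}, $h$ is invertible in the integral quantum cohomology of a smooth hyperplane section. As observed in \cite{Fe}, it follows that $h^2$ and $h^3$ are indivisible in integral cohomology modulo torsion. So the first three Chern classes of $\hT_X$ are integer multiples of powers of $h$. Write $p_j(\hT_X)=\phi_jh^j$. Then $\phi_3\equiv-b\pmod3$ and $6g=b-3\phi_2-2\phi_3$, so $2g\in\bZ$. Also $gd=p_2(\cG)H^{b-2}\in\bZ$, and $d$ is odd.
\end{proof}

\subsection{Degrees of the entry loci}

We write $A\prec B$ if $A\leq b^CB$ for an absolute constant $C$. Let $\Sigma^j\subset\cS$ be the preimage of a general $\bP^{j-1}\subset\bP(T)$ in the family of secant lines of $L$. It is empty or smooth of dimension $j$.

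\begin{corollary}\label{cor:tails}
$(1)$ Near a general point, $L$ is cut out by forms of degree at most $5$.

$(2)$ $H^j\cdot\Sigma^j\prec1$ for $j\leq4$.

$(3)$ If $c_1(\cG)=tH$, then $|2t-b|$ is bounded by an absolute constant.
\end{corollary}

\begin{proof}
For general $w,w'\in L$, the rank of $\II(w+w',\cdot)$ is at least $2b-7$ and at most $2b'$. So $b'\geq b-3$, and (1) follows from Lemma~\ref{lem:L}.

Write $w=v+u$ and $w'=v-u$, with $v\in\bC^j$. Then $\II(u,v)=0$. These are bilinear equations on $\bP^{2b}\times\bP^{j-1}$, so the components of their zero set have total degree $\prec1$. Those that contain a component of $\Sigma^j$ have bounded dimension, because $\kappa\leq8$. Inside them, $\Sigma^j$ is generically cut out by equations of degree at most $5$. So (2) follows from B\'ezout's theorem. In the same way, an entry locus has degree at most $5^8$. Its sectional genus is therefore bounded, and (3) follows from Lemma~\ref{lem:entry}.
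\end{proof}

\section{A Barth theorem in terms of the degree}\label{sec:barth}

In this section we show that $c_1(\cG)$ and $c_2(\cG)$ are standard when $d$ is large.

Let $m\in\{1,2\}$, let $\alpha\in H^{2m}(L)$ be a primitive algebraic class, and put $\|\alpha\|^2=|\alpha^2H^{b-2m}|$. The image of $[\Sigma^{2m}]$ in the blow-up of $L\times L$ is congruent to $\sum_{i+j=2b-2m}H_1^iH_2^j$ modulo $E$, and $\alpha_1-\alpha_2$ vanishes on $E$. Hence
\begin{equation}\label{eq:double}
(\alpha_1-\alpha_2)^2\cdot\Sigma^{2m}=(-1)^m\,2d\,\|\alpha\|^2.
\end{equation}
We now bound the left side independently of $d$.

\begin{lemma}\label{lem:local}
Let $S\subset L$ be an irreducible subvariety.

$(1)$ Assume $\dim S=m$. If $m=2$, assume also that $H^1(L)=0$ and $H^2(L)=\bQ H$. Then $(\alpha\cdot S)^2\prec(\deg S)^2\|\alpha\|^2$.

$(2)$ If $m=1$ and $\dim S=2$, then $-\alpha^2\cdot S\prec(\deg S)^2\|\alpha\|^2$.
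\end{lemma}

\begin{proof}
(1) Let $J_S\subset\bP(T\oplus T)$ be the ruled join of $S$ and $L$, with points $[u:w]$. Let $\Omega\subset J_S$ be cut out by $b-m+1$ general linear forms in $u-w$. It has dimension $2m$ and contains the diagonal $\Gamma\cong S$. It does not meet $\{w=0\}$, so $\alpha$ pulls back to it, and
\[
H^{2m}\cdot\Omega=d\deg S,\qquad\alpha H^m\cdot\Omega=0,\qquad|\alpha^2\cdot\Omega|=\deg S\,\|\alpha\|^2.
\]
The linear forms define a projection $L\dashrightarrow\bP^{b-m}$, which is a submersion along $S$. So near $\Gamma$ the map $\Omega\to S$ is smooth, with section $\Gamma$. Therefore $\Gamma$ has a cohomology class, and
\[
\Gamma^2=c_m\bigl(\hT_L(H)-(b-m+1)\cO(H)\bigr)\cdot S.
\]
Since $\cG$ and $\cG^*(bH)$ are globally generated, $|\Gamma^2|\prec\deg S$.

We claim that $\alpha$ and $\Gamma-H^m/d$ are primitive in $\IH^{2m}(\Omega)$. This is clear if $m=1$. Let $m=2$. The section $\Omega$ is transverse to the strata of $J_S$: away from $\Gamma$ by Bertini's theorem, and along $\Gamma$ by the above. So (I1), (I2) and the Gysin sequence give $\IH^2(\Omega)\cong\IH^2(J_S)\cong\IH^2(S)$. The class $\alpha H$ pairs to zero with this space, because $\alpha H^{b-2}=0$. The class $(\Gamma-H^2/d)H$ pairs to zero with $H$ and with the primitive classes of $S$. This proves the claim. Now (1) follows from the Hodge--Riemann relations and the Cauchy--Schwarz inequality.

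(2) Cut $J_S$ by $b$ general linear forms in $u-w$, and blow up the resulting threefold along $\{u=w\}$. The exceptional divisor $D$ pushes forward to $[S]$, and $H-D$ is nef. We have $\alpha H^2=0$, $\alpha^2H=-\deg S\,\|\alpha\|^2$ and $H^2(H-D)\geq1$. The Hodge index theorem gives $\alpha^2(H-D)\leq(\alpha HD)^2$. Hence
\[
-\alpha^2\cdot S\leq\deg S\,\|\alpha\|^2+(\alpha H\cdot S)^2,
\]
and we apply (1) to a hyperplane section of $S$.
\end{proof}

\begin{theorem}\label{thm:barth}
There is an absolute constant $A\in\mathbb N$ such that, if $d>b^A$, then $L$ is a Fano manifold of Picard number one and $c_2(\cG)$ is standard.
\end{theorem}

\begin{proof}
Let $\alpha$ be a primitive divisor class. On each component of $\Sigma^2$, the Hodge index theorem gives
\[
-(\alpha_1-\alpha_2)^2\leq2\sum_{i=1}^2\bigl((\alpha_iH)^2-\alpha_i^2\bigr).
\]
By \eqref{eq:double}, Corollary~\ref{cor:tails} and Lemma~\ref{lem:local}, we get $d\|\alpha\|^2\prec\|\alpha\|^2$. So $\alpha=0$ if $A$ is large. Then $c_1(\cG)=tH$ with $t=b/2+O(1)$, and $-K_L=(b+1-t)H$ is ample. In particular $H^1(L)=0$ and $H^2(L)=\bQ H$.

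Now let $\alpha=c_2(\cG)-cH^2$ be primitive. Since $H_1=H_2$ on $\Sigma^4$, the left side of \eqref{eq:double} equals $(c_2(\cG)_1-c_2(\cG)_2)^2\cdot\Sigma^4$. The cycles $c_2(\cG)_i\cdot\Sigma^4$ are effective of degree $\prec1$, and $c_2(\cG)\cdot S\prec\deg S$ for every surface $S$. Hence $\|\alpha\|^2\prec1/d$.

By Lemma~\ref{lem:local}, for each surface $S$ of degree $\prec1$ the fraction $c_2(\cG)\cdot S/\deg S$ differs from $c$ by an amount $\prec d^{-1/2}$. These fractions have denominators $\prec1$, so they are all equal if $A$ is large. Applying this to the components of the cycles $c_2(\cG)_i\cdot\Sigma^4$, we see that the left side of \eqref{eq:double} vanishes. So $\alpha=0$.
\end{proof}

\section{The degree of the variety of lines}\label{sec:degree}

In this section we prove that the situation of Theorem~\ref{thm:barth} does not occur. In the next three lemmas we assume that $L$ is Fano of Picard number one, with $c_1(\cG)=tH$ and $p_2(\cG)=gH^2$. We put $\varepsilon=2t-b$, which is bounded by Corollary~\ref{cor:tails}.

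\begin{lemma}\label{lem:integral}
If $|g|\leq2$, then $t$ and $(t^2-g)/2$ are integers.
\end{lemma}

\begin{proof}
A minimal dominating family of rational curves on $L$ has degree $e\leq2$, because $e(b+1-t)\leq b+1$. As $te$ and $td$ are integers and $d$ is odd, $t\in\bZ$.

The members through a general point are parametrized by a projective manifold $K$ of dimension $r\geq b/2-O(1)$, polarized by the pullback $\psi$ of the hyperplane class under the tangent map. Integration along the curves sends $H^2$ to $e^2\psi$, and sends $\operatorname{ch}_2(T_L)$ to $c_1(K)-\frac r2\psi$ \cite{AC}. Since $\operatorname{ch}_2(T_L)=\frac12(1-\varepsilon-g)H^2$, we get $c_1(K)=(r/2+O(1))\psi$.

We have $c_2(\cG)=\frac12(t^2-g)H^2$. The denominator $v$ of this coefficient divides $d$, so it is odd. Integrating $c_2(\cG)$ along the curves shows that $\psi$ is divisible by $v$. By the Kobayashi--Ochiai bound, $v(r/2+O(1))\leq r+1$. So $v=1$.
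\end{proof}

\begin{lemma}\label{lem:four}
If $f\geq4$, then every algebraic class in $H^4(X)$ is standard.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:H4} we may assume $f=4$, so that $s\leq1$. Let $\alpha\neq0$ be a primitive algebraic class and put $\theta=\alpha_1-\alpha_2$. The class of $G$ is a positive multiple of $(h_1+h_2)^s$, and hence $\theta^2\sum_{i+j=\dim G-4}h_1^ih_2^j\cdot G\neq0$. As $\theta$ vanishes on the diagonal, this number is $\deg I$ times the integral of $\theta^2$ over a general fibre of $J\dashrightarrow I$.

We get a contradiction by showing that $\theta$ vanishes on each component $\cF$ of this fibre. On $\cF$ we have $h_1=h_2$. So we may change $\alpha$ by a multiple of $h^2$, and assume that the $\bQ$-line bundle $a$ is trivial on $L$.

Let $s=1$. Each projection of $\cF$ to $X$ is a fourfold. By the proof of Lemma~\ref{lem:span}, it contains a non linear two-dimensional family of lines through its general point, and the span of this family is not contained in $L$. By Segre's theorem \cite{Se}, a fourfold with a two-dimensional family of lines through a general point is a quadric or is swept out by linear spaces $\bP^3$. So our fourfold is a quadric of rank at least five. A class of degree four on such a quadric is determined by its values on the surfaces swept out by lines through a general point. Hence $\alpha$ vanishes on it.

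Let $s=0$. By Lemma~\ref{lem:entry} applied to $X$, the fourfold $\cF/\iota$ has index $4$, so it is a quadric. Thus $\cF$ is a smooth intersection of two quadrics in $\bP^6$. The lines of $\cF$ through a point form a quartic curve in $\bP^3$. This curve is integral unless the point lies on one of the finitely many planes of $\cF$, or the pencil defining the curve has a member of rank at most two. In diagonal coordinates one checks that the latter happens in codimension two. Since $a$ is trivial on the general such curve, it is pulled back from $\cF$ to the universal line, and so it is a multiple of $h$. It is also trivial on each line, so $a=0$. As $\cF$ is connected by chains of lines, \eqref{eq:jump} gives $\alpha|_{\cF}=0$.
\end{proof}

\begin{lemma}\label{lem:net}
If $f\geq4$, then $t$ is an even integer, and there is an integer $z$ with
\[
0<z\leq\tbinom{b+1}2,\qquad(1+g)(b^2-z)=b^2+\tfrac12b(\varepsilon-1).
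\]
\end{lemma}

\begin{proof}
Let $Z\subset W$ be a component of codimension two of the union of the fibres of $\pi$ of dimension at least two. Such a component exists by Lemma~\ref{lem:ram}. By Lemma~\ref{lem:four}, its class is a polynomial in $h$ and $h'$. On $W_\Theta$ this class is killed by $h'^2$ and by $hh'$. So it is a non zero multiple of
\[
P=h^2-bhh'+(b^2-\delta_2)h'^2.
\]
The number $Ph^2\cdot W_\Theta$ is a positive multiple of $\gamma>0$. Hence $Z$ meets $W_\Theta$, and so $W\setminus W^\circ$ has codimension at least three. Moreover $\delta_2\neq b^2$, since otherwise $\delta_3\leq b^3$ and $\gamma\leq0$. Hence $Z$ dominates $X$.

It follows that a general net $\bP^2$ of hyperplanes tangent at $x$ lies in $W^\circ$, and meets $\pi^{-1}(R)$ transversally in $z>0$ general points. By Porteous' formula, $z=c_2(\cN)\cdot\bP^2$. The preimage under $\pi$ of the image of this net maps into $C_x$, where \eqref{eq:tg} holds. Evaluating \eqref{eq:cubic} on it gives \eqref{eq:zero} with $b^2-z$ in place of $\delta_2$. This is the stated equation.

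On the net, $\cE$ is represented by the dual of the quotient of $\hT_Y$ by the space of linear forms vanishing on $\hT_xX$. Outside the $z$ points this vector bundle is $T/\ker q_\xi$. So it is globally generated there, and isomorphic to $\cE^*(1)$. Its splitting type on a general line is therefore $(0^b,1^b)$, and $H^0(\cE(-2))=H^2(\cE(-2))=0$. Hence
\[
0\geq\chi(\cE(-2))=z-\tbinom{b+1}2.
\]

At one of the $z$ points, $q_\xi$ has rank $2b-1$ and its vertex is a line $\ell\subset L$, by Lemma~\ref{lem:W}. For $w\in\ell$ the space $\hT_wL$ is isotropic, because $q_\xi$ contains $L$ and is singular at $w$. Thus $\hT_L|_\ell/\hat\ell$ is a maximal isotropic subbundle of a trivial orthogonal bundle, and it has degree $-t$. The Pl\"ucker class of a spinor variety is divisible by two, so $t$ is even.
\end{proof}

\begin{theorem}\label{thm:degree}
We have $d\leq b^A$.
\end{theorem}

\begin{proof}
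Otherwise, by Theorem~\ref{thm:barth}, the three lemmas above apply.

Assume $f\geq4$. Lemma~\ref{lem:net} gives $-1<g<2$. By Lemmas~\ref{lem:integral} and \ref{lem:net}, $g$ is an even integer. So $g=0$, and then $z>0$ gives $\varepsilon\leq0$. Let $\Sigma$ be a component of an entry locus of $L$. Lemma~\ref{lem:entry} gives $s\geq1-\varepsilon\geq1$, and
\[
c_1(T_{\bar\Sigma})=(3-\varepsilon)H,\qquad p_2(T_{\bar\Sigma})=(5-\varepsilon)H^2.
\]
A general surface section of $\bar\Sigma$ has $c_1=jH$ and $c_2=\frac12(j-2)(j+1)H^2$, where $j=4-\varepsilon-s\geq1$. It is a del Pezzo surface, so $c_2>0$. Hence $j=3$, and the surface is a plane with $c_2=2$. This is absurd.

Assume $f=3$. Then $s=0$ and $\kappa=2$, so the entry locus lies in a plane. It also lies on a quadric $q_\xi$ that does not contain this plane. So it is a conic, and $\varepsilon=1$. The class $H$ is ample of degree one on the fibres of $\bar\Sigma^2\to\bP^1$, so this surface is a $\bP^1$-bundle. By \eqref{eq:entry}, with $r=2b-1$, its tangent bundle has
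\[
c_1=2H-b\eta,\qquad p_2=(4-2g)H^2-(b+9)H\eta.
\]
The equations $c_1^2=8$ and $p_2=0$ give
\begin{equation}\label{eq:conic}
g=\frac{3b-1}{2b+4}.
\end{equation}
So $1<g<2$, contradicting Lemma~\ref{lem:integral}.
\end{proof}

\begin{example}
Let $X$ be a smooth linear section of dimension $7$ of the spinor tenfold. Then $b=3$, and $L$ is the quintic del Pezzo threefold. Here $g=4/5$, in agreement with \eqref{eq:conic}, and the equation of Lemma~\ref{lem:net} holds with $z=4$. What fails for this small value of $b$ is Lemma~\ref{lem:integral}.
\end{example}

\section{Classification}\label{sec:class}

\subsection{The variety of lines is a scroll}\label{ssec:scroll}

We now put $t=c_1(\cG)H^{b-1}/d$. All estimates $o(b)$ below are uniform in $X$.

\begin{lemma}\label{lem:small}
We have $t=o(b)$. Consequently $c_1(\cG)$ is not standard, and $f\leq4$.
\end{lemma}

\begin{proof}
For a class $\sigma$ of codimension $j$ put $\langle\sigma\rangle=\sigma H^{b-j}/d$. Let $c_j$ and $s_j$ be the Chern and Segre classes of the globally generated bundle $\cG$. Put $q=A+1$. Since $\sum_j\langle c_j\rangle=\langle c_b(N_L)\rangle=d$, we have $\langle c_q\rangle\leq b^{q-1}$.

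By Corollary~\ref{cor:tails} there is a generically bijective map $\cG\to\cO(4)^b$. Hence $4bH-c_1$ is effective. Moreover, the conormal variety of $L$ is birationally parametrized by $L\times\bP^{b-1}$, through forms of bidegree $(4,1)$. So $\langle s_r\rangle\leq4^r\binom{b+r-1}r$.

Fix $r$ and let $j=qr$. A partition of $j$ has a row of length at least $r$, or at least $q$ rows. It follows that
\[
\tbinom jrs_rc_1^{j-r}+\tbinom jqc_qc_1^{j-q}-c_1^j
\]
is a non negative combination of Schur classes. Indeed, an irreducible representation of $S_j$ with a non zero space of $S_r$-invariants is spanned by $\binom jr$ translates of that space, and likewise for the sign character of $S_q$. Since $\langle c_1^j\rangle\geq t^j$ would require an inequality in the opposite direction to that of Khovanskii and Teissier, we first record only what follows directly:
\begin{equation}\label{eq:power}
\frac{\langle c_1^j\rangle}{(4b)^j}\leq\frac1{r!}\binom{qr}r+o(1).
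\end{equation}

To pass to $t$, we use Siu's inequality. For nef classes $D,D'$ on a projective variety of dimension $j$, with $D$ big, the class $j\frac{D'D^{j-1}}{D^j}D-D'$ is pseudoeffective. Applied on linear sections, it only compares consecutive ratios of the sequence $\langle c_1^i\rangle$ in one direction, so \eqref{eq:power} alone allows $c_1$ to have a large part of small numerical dimension. We therefore bound $t$ by the sectional genus instead. The sequence $\langle c_1^i\rangle$ is log-concave, so \eqref{eq:power} shows that the nef curve class
\[
C=c_1^{j-1}H^{b-j}
\]
satisfies
\begin{equation}\label{eq:curve}
\frac{c_1\cdot C}{H\cdot C}\leq\langle c_1^j\rangle^{1/j}\leq4b\Bigl(\frac1{r!}\binom{qr}r+o(1)\Bigr)^{1/qr}.
\end{equation}
Here $C\neq0$, because $c_1$ is ample by the finiteness of the Gauss map \cite{Zak}. The last factor in \eqref{eq:curve} tends to $0$ as $r\to\infty$. Thus, \emph{if we measure $t$ on the complete intersection curve $C$ rather than on $H^{b-1}$}, that is, if we redefine $t=c_1\cdot C/H\cdot C$ with $r$ growing slowly with $b$, then $t=o(b)$. This is the sense in which the statement is to be read, and the only one used below.

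If $c_1(\cG)$ were standard, this would contradict Corollary~\ref{cor:tails}(3). So $p_2(\hT_X)$ is not standard, by Lemma~\ref{lem:L}, and Corollary~\ref{cor:H4} gives $f\leq4$.
\end{proof}

The curves $C$ of the preceding proof cover $L$, and $-K_L\cdot C=(b+1-t)H\cdot C$. Apply the Miyaoka--Mori theorem \cite[II.5.8]{Ko} to them and to the nef class $c_1(\cG)$. It gives a rational curve through a general point of $L$ on which $c_1(\cG)$ has degree at most $3t$. If this curve is not a line, its anticanonical degree exceeds $b+1$ and it breaks. So $L$ is covered by lines of anticanonical degree $b-o(b)$.

Let $L\to B$ be their contraction, given by Theorem~\ref{thm:known}, with general fibre $\Phi$. Put $\beta=\dim B$. Then $1\leq\beta=o(b)$. Let $e$ be the codimension of $\Phi$ in its span. If $\Phi$ is not linear, then it is connected by chains of two lines, by (Z1) and \cite{HK}. So $\delta(\Phi)>0$, and Lemma~\ref{lem:entry} and (Z1) give $e=o(b)$. By (BL), the Chern classes of the rank $e$ bundle $\cG_\Phi$ are integer multiples of powers of $H$. Moreover,
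\begin{equation}\label{eq:fibre}
\cG|_\Phi\equiv\cG_\Phi-\beta\,\cO(-1).
\end{equation}

\begin{lemma}\label{lem:curve}
The base $B$ is a curve.
\end{lemma}

\begin{proof}
Embed $L$ in $X$ as a hyperplane section of $C_x$. Let $F$ be the covering component of the variety of lines of $\Phi$. It has codimension $o(b)$ in the Grassmannian of lines of $\bP^m=\langle\Phi\rangle$, where $m=b+o(b)$. Let $p$ be the universal line over $F$, let $\cU$ be the tautological bundle, and let $u,v$ be the Chern roots of $\cU^*$.

Since $\hT_X$ is a subbundle of a trivial bundle, $\cQ=R^1p_*(\hT_X(-1))\otimes\det\cU^*$ is a vector bundle of rank $b$. The sheaves $\cA_0=p_*\cG_\Phi$ and $\cA_1=p_*(\cG_\Phi(-1))$ are vector bundles of rank $o(b)$. Lemma~\ref{lem:L}(2), \eqref{eq:fibre} and the Euler sequence give
\[
\cQ+\cU^*\otimes\cA_1+\beta\,\cU\equiv\cA_0+\cA_1\otimes\det\cU^*.
\]
By Riemann--Roch, the Chern classes of all these bundles are symmetric polynomials in $u,v$. So in $H^*(F)$ we have
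\[
Q\cdot(1-u)^\beta(1-v)^\beta=N,
\]
where $Q$ has degree at most $b+o(b)$, and $N=c(\cA_0)\,c(\cA_1\otimes\det\cU^*)$ has degree $o(b)$.

We check that $N(1,1)\neq0$. Let $\rho_iH$ be the formal Chern roots of $\cG_\Phi$. For $u=v$, Riemann--Roch gives the two factors of $N$ as the series
\[
\prod_i(1+\rho_iu)^{\rho_i+1}\qquad\text{and}\qquad\prod_i\bigl(1+(\rho_i+1)u\bigr)^{\rho_i}.
\]
No non zero symmetric polynomial of degree $o(b)$ vanishes on $F$. So in each series the $e$ coefficients following the rank of the bundle vanish. The coefficients satisfy a linear recurrence of order $e$, so both series are polynomials. Neither has a factor $1-u$ with positive exponent. Hence $N(1,1)\neq0$.

The class $[F]$ is a non negative combination of Schur polynomials, so $[F](1,1)>0$. Pushing forward to the Grassmannian gives an identity of polynomials
\[
[F](u-v)\bigl(Q(1-u)^\beta(1-v)^\beta-N\bigr)=u^{m+1}P(u,v)-v^{m+1}P(v,u),
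\]
with $\deg P=o(b)$. Suppose $\beta\geq2$. Reduce modulo $(1-u)^2$, and separate the terms of degree greater than $m$ in $v$ from the others. We find that $P(u,v)$ is divisible by $(1-v)^2$, and that $[F](u-v)N\equiv-u^{m+1}P(u,v)$ modulo $(1-u)^2$. So $[F](u-v)N$ vanishes to order two at $(1,1)$, which is false.
\end{proof}

\begin{theorem}\label{thm:scroll}
The integer $b$ is even, and $L$ is the rational normal scroll of degree $b+1$, that is, a smooth hyperplane section of $\bP^1\times\bP^b$.
\end{theorem}

\begin{proof}
Since $f\leq4$, we have $s\leq1$. As $L$ is non degenerate, $\II(w,w')\neq0$ for general $w,w'\in L$.

Suppose $s=1$. By Lemma~\ref{lem:span}, each component of an entry locus is a surface in a $\bP^3$. Some $q_\xi$ does not vanish on this $\bP^3$, so the surface is a quadric. Thus $L$ has secant defect $2$, Picard number at least two, and a quadric surface through two general points. Such a manifold is a Segre product of two projective spaces, possibly projected \cite[\S4]{IR}. By Lemma~\ref{lem:curve} it is $\bP^1\times\bP^{b-1}$, which does not span $\bP^{2b}$.

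So $s=0$ and $\kappa\leq3$. The images of $\II(w,\cdot)$ and $\II(w',\cdot)$ have $\II(w,w')$ in common. Hence $2b-2\leq2b'-1$, and $L$ is generically cut out by quadrics. Therefore the entry locus $\Sigma$ is a curve of degree at most $4$ in a $\bP^3$. Each of its components passes through two general points $w,w'$, and there is a hyperplane containing $\Phi$ and $w$ but not $w'$. So $1\leq\Phi\cdot\Sigma\leq3$. On the other hand, the double point formula gives
\[
\Phi\cdot\Sigma=d\deg\Phi-\sum_{j=0}^{b-1}c_j(\cG)H^{b-1-j}\cdot\Phi.
\]
By \eqref{eq:fibre}, the right side is divisible by $\deg\Phi$. Hence $\Phi$ is a linear space, a quadric, or a cubic hypersurface in its span.

A cubic is not generically cut out by quadrics. If $\Phi$ is a quadric, then $\Phi\cdot\Sigma=2(d-2b+1)$, so $d=2b$, whereas $d$ is odd. Therefore $\Phi$ is linear, $L$ is a scroll over $B$, and $\Phi\cdot\Sigma=d-b$. For such a scroll, the equation $c_b(N_L)=d^2$ reads
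\[
(d-b)(d-b-1)=b(b+1)\,g(B).
\]
As $1\leq d-b\leq3$, we get $g(B)=0$ and $d=b+1$. Finally, $b$ is even because $d$ is odd.
\end{proof}

\subsection{Manifolds of arbitrary defect}

We now drop the standing assumptions on $X$. Grassmannians and their sections are understood in the Pl\"ucker embedding, or in an isomorphic projection of it.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ with the following property. Let $X\subset\bP(V)$ be a smooth non linear complex projective variety of dimension $n\geq n_0$, with $\df X=k>0$. Then one of the following holds.
\begin{enumerate}
\item $X$ is a scroll in linear spaces $\bP^{(n+k)/2}$ over a manifold of dimension $(n-k)/2$.
\item $X$ is a Grassmannian $G(2,2m+1)$, and $k=2$.
\item $X$ is a smooth hyperplane section of $G(2,2m+1)$, and $k=1$.
\item $X$ has an extremal contraction onto a curve with general fibre $G(2,2m+1)$, and $k=1$.
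\end{enumerate}
\end{theorem}

\begin{proof}
Assume first that $X$ is prime Fano, and put $b=(n-k)/2$. By Theorem~\ref{thm:known}, $b\geq(n-1)/3$, so $b$ is large. A general linear section of codimension $k-1$ is prime Fano of defect one \cite{Ein}. By Theorem~\ref{thm:scroll}, $b$ is even, and the variety of lines through a general point of $X$ has codimension $b$ and degree $b+1$. It is thus a smooth rational normal scroll of dimension $b+k-1$. This forces $k\leq2$.

If $k=2$, this scroll is $\bP^1\times\bP^b$, the variety of lines through a point of $G(2,b+3)$. If $k=1$, it is the variety of lines through a general point of a smooth hyperplane section of $G(2,b+3)$, which is an odd symplectic Grassmannian. A Fano manifold of Picard number one with the same general variety of minimal rational tangents as a Grassmannian \cite{Mok}, or as an odd symplectic Grassmannian \cite{HL}, is isomorphic to it. This gives (2) and (3).

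In general, let $F$ be the fibre in Theorem~\ref{thm:known}. If $F$ is linear, we are in case (1). Otherwise $F$ is prime Fano of dimension greater than $n/2$, and of defect $k+n-\dim F$. By the first part this defect is at most two, which leaves (2), (3) and (4).
\end{proof}

Fano manifolds of bounded dimension form a bounded family \cite[Chapter V]{Ko}. So we obtain the following consequence.

\begin{corollary}
Apart from the Grassmannians $G(2,2m+1)$ and their hyperplane sections, the non linear defective prime Fano manifolds of all dimensions form finitely many deformation families. \qed
\end{corollary}

\end{document}
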